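\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\fraku}{\mathfrak{u}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\cof}{\mathrm{cof}}
\newcommand{\Hull}{\mathrm{Hull}}
\newcommand{\seq}[1]{\langle #1\rangle}
\newcommand{\ZFC}{\mathsf{ZFC}}

\title{Regular ultrafilters and the ultrafilter number function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that if no inner model has a measurable cardinal, then $\fraku(\ka)=2^\ka$ for every cardinal $\ka\ge 2^\om$. This rests on two theorems. First, under the same assumption every uniform ultrafilter is regular, which settles the case left open by Donder. Second, in $\ZFC$, every regular ultrafilter over a cardinal $\ka=\ka^\om$ has character $2^\ka$. Hence the existence of a nonregular uniform ultrafilter and the inequality $\fraku(2^\om)<2^{2^\om}$ are each equiconsistent with a measurable cardinal. The latter answers a question of Raghavan and Shelah.
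\end{abstract}
\maketitle

\section{Introduction}
The \emph{character} $\chi(\calU)$ of an ultrafilter $\calU$ is the least size of a base for it, and the \emph{ultrafilter number} $\fraku(\ka)$ is the least character of a uniform ultrafilter over $\ka$. The basic problem about this invariant, going back to Kunen, is when it can be smaller than $2^\ka$. This can happen at a supercompact cardinal (Carlson, see \cite{RS}) and at singular cardinals (\cite{GS}, \cite{GGS}). Raghavan and Shelah \cite{RS} forced $\fraku(2^\om)<2^{2^\om}$ from a measurable cardinal. They asked for the consistency strength of this inequality, for which they had no large cardinal lower bound. The analogous question at an inaccessible cardinal is recorded in \cite{HS}.

Usuba \cite{U} studied the function $\ka\mapsto\fraku(\ka)$ as a whole, and proved that it is monotone unless some inner model has a measurable cardinal. It is natural to ask for more.
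\begin{question}
In the absence of large cardinals, which function is $\ka\mapsto\fraku(\ka)$?
\end{question}
From the continuum upward we give a complete answer.
\begin{thm}[Theorem \ref{value}]\label{main1}
Suppose there is no inner model with a measurable cardinal. If $\ka\ge2^\om$, then every uniform ultrafilter over $\ka$ has character $2^\ka$. In particular $\fraku(\ka)=2^\ka$.
\end{thm}

The proof goes through regularity. An ultrafilter is \emph{$(\om,\la)$-regular} if it has $\la$ members such that no point lies in infinitely many of them. An ultrafilter over $\ka$ is \emph{regular} if it is $(\om,\ka)$-regular. Whether every uniform ultrafilter is regular is an old problem of Gillman and Keisler. Prikry \cite{P} gave a positive answer for $\om_1$ in $L$. Large cardinal strength was then extracted from various failures of regularity by Ketonen \cite{Ke}, by Donder, Jensen and Koppelberg \cite{DJK}, and by Deiser and Donder \cite{DD}.

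The best general result is due to Donder \cite{Do}. If there is no inner model with a measurable cardinal, then uniform ultrafilters over singular cardinals are regular, and uniform ultrafilters over a regular $\ka$ are $(\om,\la)$-regular for all $\la<\ka$. He also obtained full regularity when the core model computes $\ka^+$ correctly. The general case $\la=\ka$ remained open; see the discussion after Theorem 1.6 in Lipparini \cite{L}. We settle it.
\begin{thm}[Theorem \ref{regular}]\label{main2}
If there is no inner model with a measurable cardinal, then every uniform ultrafilter over an infinite cardinal is regular.
\end{thm}

The second ingredient is a theorem of $\ZFC$. Let $\cof({}^\ka\om)$ be the cofinality of the set of functions from $\ka$ to $\om$ under everywhere domination, and let $\mathfrak d=\cof({}^\om\om)$.
\begin{thm}[Theorem \ref{char}, Corollary \ref{maxchar}]\label{main3}
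If $\calU$ is $(\om,\ka)$-regular, then $\cof({}^\ka\om)\le\max(\chi(\calU),\mathfrak d)$. If $\ka^\om=\ka$, then every regular ultrafilter over $\ka$ has character $2^\ka$.
\end{thm}
The invariant $\cof({}^{\om_1}\om)$ was studied by Jech and Prikry \cite{JP}, and Benhamou, Moore and Serafin \cite{BMS} compared ${}^{\om_1}\om$ with ultrafilters in the Tukey order. Wu \cite{W} recently used scales to bound the character of regular ultrafilters over $\om_\om$ from below.

Together these results give exact consistency strengths.
\begin{thm}[Theorem \ref{equi}]
Over $\ZFC$, the following are equiconsistent:
\begin{enumerate}
\item There is a measurable cardinal.
\item Some uniform ultrafilter over an infinite cardinal is not regular.
\item $\fraku(2^\om)<2^{2^\om}$.
\end{enumerate}
\end{thm}
It also follows that $\fraku(\ka)<2^\ka$ at a strongly inaccessible $\ka$ requires an inner model with a measurable cardinal.

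Let us indicate the proof of Theorem \ref{main2}. As in \cite{Ke}, \cite{DJK} and \cite{DD}, we collapse small hulls of the core model and study the supremum of the canonical functions in the ultrapower. The main difficulty is that the ultrafilter need not have a least function. To overcome it we use the substructure $N_0$ of the ultrapower given by the functions with fewer than $\ka$ values. Nonregularity makes cofinally many approximations to a singularizing function fall into $N_0$, and this contradicts the regularity of $\ka^+$.

\section{Preliminaries}
Let $\calU$ be a uniform ultrafilter over a regular cardinal $\ka$. A \emph{least function} of $\calU$ is a function $f:\ka\to\ka$ that is least, modulo $\calU$, among those exceeding every constant. $\calU$ is \emph{weakly normal} if the identity is a least function. We write $f_*(\calU)=\{X\mid f^{-1}(X)\in\calU\}$. If $f_*(\calU)$ is regular, then so is $\calU$.

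\begin{thm}[Donder, Theorem 4.1 in \cite{Do}]\label{donder}
If there is no inner model with a measurable cardinal, then every uniform ultrafilter over a singular cardinal is regular.
\end{thm}
\begin{thm}[Kanamori \cite{Ka}]\label{kanamori}
Every nonregular uniform ultrafilter over $\om_1$ has a least function.
\end{thm}
\begin{thm}[Raghavan and Shelah \cite{RS}]\label{RSthm}
If there is a measurable cardinal, then $\fraku(2^\om)<2^{2^\om}$ holds in some forcing extension.
\end{thm}

For premice with measures of order zero we follow Zeman \cite{Z}. Thus a measure with index $\beta$ lives on the largest cardinal of the level of height $\beta$. We write $M|\beta$ for the $\beta$-th stage of $M$ without its top measure, using the $S$-hierarchy at successor stages. An iteration is \emph{simple} if it has no drops.

Put $Z_\eta=\om\times\eta^{<\om}$. For a $J$-structure $H$ with canonical $\Sigma_1$ Skolem function $h_H$ and a finite set $p$ of ordinals, let
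\[
\Hull^H(\eta,p)=\{h_H(z,p)\mid z\in Z_\eta\}.
\]
Finite sets of ordinals are well-ordered by comparing their decreasing enumerations lexicographically. The \emph{reducts} of a premouse $R$ are defined as follows. Let $R^0=R$, let $\rho_k$ be the height of $R^k$, and let $\rho_{k+1}$ be its $\Sigma_1$-projectum. If $R^k=\Hull^{R^k}(\rho_{k+1},p)$ for some $p$, let $p_k$ be the least such $p$, and let $R^{k+1}$ be the reduct determined by $p_k$. All reducts of a sound premouse exist.

The next theorem collects the standard facts we need about the Dodd--Jensen core model $K$; see \cite{DJ1}, \cite{DJ2} and \cite[Chapters 1, 3--7]{Z}. A family is \emph{countably complete} if each countable subfamily has nonempty intersection.
\begin{thm}\label{K}
Suppose there is no inner model with a measurable cardinal.
\begin{enumerate}[{\rm(K1)}]
\item Every set $X$ of ordinals is contained in some $Y\in K$ with $|Y|\le|X|+\om_1$. In particular the singular cardinal hypothesis holds.
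\item The ultrapower of $K$ by a nonprincipal ultrafilter on $\mathcal P(\la)\cap K$ is ill-founded. So no such ultrafilter is countably complete, and $K$ has no total measure.
\item Every mouse belongs to $K$. Iterability is downward absolute to transitive models of $\ZFC^-$, and upward absolute from those containing $\om_1$.
\item A mouse has at most one total measure, so its simple iterates form a single sequence $\seq{R_i}$. The critical points $\ka_i$ form a continuous sequence, and the $i$-th index lies between $\ka_i$ and $\ka_{i+1}$. The $\ka_k$ with $i\le k<l$ are $\Sigma^*$-indiscernibles over the image of $R_i$ in $R_l$, and generate $R_l$ over that image. Every mouse is a simple iterate of its core, and simple iteration preserves the core.
\item Suppose the coiteration of two mice uses only critical points $\ge\la$. Then either they have a common simple iterate, or one of them contains every subset of $\la$ that is $\Sigma_1$ over a reduct of the other.
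\item Let $P$ be a mouse with no total measure. In the coiteration of $K$ with $P$, the $P$-side does not move and $P$ is an initial segment of the last model on the $K$-side. If the $K$-side moves, its first step is a drop.
\item Let $M$ be the last model of an iteration with a drop, all of whose critical points are below $\eta$. Then $M^m=\Hull^{M^m}(\eta,p)$ for some $m$ and $p$.
\item Let $Q$ be a mouse and $\sigma:\bar H\to Q^n$ a cardinal preserving $\Sigma_0$-embedding, where $\bar H$ is an amenable $J$-structure, and is a premouse if $n=0$. Then $\bar H=\bar Q^n$ for a unique premouse $\bar Q$ such that $\sigma$ extends to a map $\bar Q\to Q$ which, for $k<n$, is $\Sigma_1$-elementary from $\bar Q^k$ to $Q^k$ and preserves $p_k$. If $\sigma$ is the identity on $\rho_{n+1}(\bar Q)$, then $\bar Q$ is a mouse.
\item If $\seq{K|c,F}$ and $\seq{K|c,F'}$ are active premice and $F,F'$ are countably complete, then $F=F'$.
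\end{enumerate}
\end{thm}
Item (K8) is the downward extension of embeddings lemma together with the iterability part of the condensation lemma. Item (K9) is the bicephalus lemma.

\section{Characters of regular ultrafilters}
In this section we work in $\ZFC$ and prove Theorem \ref{main3}.

\begin{thm}\label{char}
If $\ka$ is infinite and $\calU$ is an $(\om,\ka)$-regular ultrafilter over a set $S$, then $\cof({}^\ka\om)\le\max(\chi(\calU),\mathfrak d)$.
\end{thm}
\begin{proof}
Let $\theta=\max(\chi(\calU),\mathfrak d)$ and fix a base $\mathcal G$ of size $\chi(\calU)$. Take finite sets $s_i\subseteq\ka$ ($i\in S$) such that $\{i\mid\xi\in s_i\}\in\calU$ for every $\xi<\ka$. A member of $\mathcal G$ is contained in only finitely many of these $\ka$ sets, so $\ka\le\theta$. For $\delta\le\ka$ and $y\in{}^\delta\om$, let $m_y(i)=\max y[s_i\cap\delta]$, where $\max\emptyset=0$.

First suppose the linear order ${}^S\om/\calU$ has cofinality $\le\theta$. For $k:S\to\om$ and $A\in\mathcal G$, the set $\{y\in{}^\ka\om\mid m_y\le k\text{ on }A\}$ is pointwise bounded, because every $\xi$ lies in $s_i$ for some $i\in A$. Since $\theta$ such sets cover ${}^\ka\om$, we are done.

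Now suppose that any $\theta$ functions from $S$ to $\om$ are bounded modulo $\calU$. We prove $\cof({}^\delta\om)\le\theta$ by induction on $\delta\le\ka$. Take a family $\mathcal D$ of size $\le\theta$ that contains a cofinal subset of ${}^\xi\om$ for each $\xi<\delta$. Choose $k,k':S\to\om$ such that, modulo $\calU$,
\[
m_f\le k\ \text{ for all }f\in\mathcal D,\qquad u\circ k\le k'\ \text{ for all }u\in{}^\om\om.
\]
The second choice is possible since $\mathfrak d\le\theta$. For $y\in{}^\delta\om$, let $X_y$ be the set of $i\in S$ such that $y(\xi)>k(i)$ for some $\xi\in s_i\cap\delta$, and the least such $\xi$ satisfies $y(\xi)\le k'(i)$. As $\mathcal G$ is a base, ${}^\delta\om$ is covered by the sets
\[
\{y\mid A\subseteq X_y\}\quad\text{and}\quad\{y\mid A\cap X_y=\emptyset\}\qquad(A\in\mathcal G).
\]
It suffices to show that each of them is pointwise bounded.

Let $B$ be one of the two sets associated with $A$, and suppose it is unbounded. Let $\xi$ be least such that $E=\{y(\xi)\mid y\in B\}$ is infinite. Some $f\in\mathcal D\cap{}^\xi\om$ dominates $y\restriction\xi$ for all $y\in B$. Let $u(m)$ be the least element of $E$ above $m$. We can find $i\in A$ with $\xi\in s_i$, $m_f(i)\le k(i)$ and $u(k(i))\le k'(i)$. Take $y,y'\in B$ with $y(\xi)=u(k(i))$ and $y'(\xi)>k'(i)$. For both functions, $\xi$ is the first element of $s_i$ at which the value exceeds $k(i)$. Hence $i\in X_y\setminus X_{y'}$, contrary to the definition of $B$.
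\end{proof}

The next lemma is folklore. Its first part uses the independent functions of \cite{EK}.
\begin{lemma}\label{cof}
$\cof({}^\ka\om)=2^\ka$ holds if $\ka^\om=\ka$. Under the singular cardinal hypothesis it holds for all $\ka\ge2^\om$.
\end{lemma}
\begin{proof}
Suppose $\ka^\om=\ka$. There are $\ka$ pairs $(a,\phi)$ where $a\subseteq\ka$ is countable and $\phi$ is a countable partial function from $\mathcal P(a)$ to $\om$. For $x\subseteq\ka$, let $y_x(a,\phi)=\phi(x\cap a)$ if this is defined, and $0$ otherwise. Given distinct $x_n$ ($n<\om$), there is a pair with $y_{x_n}(a,\phi)=n$ for all $n$. So each function dominates only finitely many of the $y_x$.

Assume the singular cardinal hypothesis and $\ka^\om>\ka\ge2^\om$. Then $\ka>2^\om$ and $\cf(\ka)=\om$. Let $\mu=\cof({}^\ka\om)$. The first part, applied to the regular cardinals between $2^\om$ and $\ka$, gives $\mu\ge2^{<\ka}$. Splitting $\ka$ into $\om$ sets of size $\ka$ and diagonalizing shows that $\cf(\mu)>\om$. Thus $\mu=\mu^\om\ge(2^{<\ka})^\om=2^\ka$.
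\end{proof}

Since $\mathfrak d\le2^\om$, we obtain:
\begin{cor}\label{maxchar}
Suppose that $\ka^\om=\ka$, or that $\ka\ge2^\om$ and the singular cardinal hypothesis holds. Then every regular ultrafilter over $\ka$ has character $2^\ka$.
\end{cor}

\section{Singularizing mice}
In this section and the next two, we assume that there is no inner model with a measurable cardinal. Here we isolate the fine structure used in the main proof. The letters $c$ and $g$ denote infinite ordinals closed under G\"odel pairing.

\begin{define}
Say that $c$ is \emph{$\Sigma_1$-singular over $H$} if $\Hull^H(\eta,q)\cap c$ is cofinal in $c$ for some $\eta<c$ and some $q$. A pair $(R,n)$ \emph{singularizes} $c$ if $R$ is a mouse, $R^n$ exists and has height $\ge c$, and:
\begin{enumerate}[(a)]
\item $c$ is a regular cardinal of $R$, or is the height of $R$.
\item $R^n=\Hull^{R^n}(c,p)$ for some $p$.
\item $c$ is $\Sigma_1$-singular over $R^n$.
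\end{enumerate}
The pair is \emph{minimal} if $c$ is not $\Sigma_1$-singular over $R^k$ for any $k<n$. With $p$ least as in (b) and $\eta<c$, let
\[
F(R,n,c,\eta)=\{(z,\beta)\in Z_\eta\times c\mid h_{R^n}(z,p)=\beta\}.
\]
\end{define}
By (b) and (c), the range of this partial function is cofinal in $c$ for all large $\eta<c$.

\begin{lemma}\label{exist}
Suppose that $M=K$ and $g$ is singular in $K$, or that $M$ is as in {\rm(K7)}, has height $\ge g$, and $\eta<g$. Then some minimal pair $(Q,n)$ with $Q|g=M|g$ singularizes $g$.
\end{lemma}
\begin{proof}
Let $Q$ be the first proper level of $M$ of height $\ge g$ over which $g$ is definably singular. If there is none, let $Q=M$. Then (a) holds. If $g\le\rho_k$, $Q^{k+1}$ exists, and $g$ is not $\Sigma_1$-singular over $Q^k$, then $g\le\rho_{k+1}$. So there is a least $n$ such that $g$ is $\Sigma_1$-singular over $Q^n$, and $g\le\rho_n$. For a proper level this follows from soundness. For $Q=M$ it follows from (K7), which gives $n\le m$.

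By (a), a singularizing function codes a subset of $g$ outside $Q$, so $\rho_{n+1}\le g$. Now (b) follows from the existence of $Q^{n+1}$, or from (K7) if $Q=M$ and $n=m$.
\end{proof}

\begin{lemma}\label{few}
For each $c$, only countably many pairs $(R,n)$ with $R|c=K|c$ singularize $c$.
\end{lemma}
\begin{proof}
Let $\la$ be the largest cardinal of $K|c$ if there is one, and let $\la=c$ otherwise. Take two such pairs $(R,n)$ and $(R',n')$. The coiteration of $R$ and $R'$ uses indices $\ge c$, hence critical points $\ge\la$.

We find a subset of $\la$ that is $\Sigma_1$ over $R^n$ and is not in $R'$. Let $F=F(R,n,c,\eta)$ have cofinal range. If $\la=c$, a code for $F$ works, by (a) for $R'$. If $\la<c$, let $a_z$ be the least subset of $\la$ in $K|c$ that is not in $K|F(z)$, and code the sequence of the $a_z$ by a set $A\subseteq\la$. If $A\in R'$, then $A\in K|c$ by (a) and acceptability. All the $a_z$ would then lie in one $K|\beta$ with $\beta<c$, which is impossible.

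By symmetry and (K5), $R$ and $R'$ have a common simple iterate. So by (K4) all the mice in question occur in the simple iteration $\seq{R_i}$ of a single core. Let $R_i$ be the first of them, and $R_l$ a later one. The two agree below $c$, so the $i$-th index is $\ge c$ and $\ka_{i+1}>c$. By (b), $R_l$ is generated by $c$ and finitely many parameters. Hence it is generated over the image of $R_{i+1}$ by finitely many critical points. By indiscernibility, $l<i+\om$.
\end{proof}

The following lemma is the first step of Jensen's construction of a global square sequence (see \cite{JZ}). We prove it because our $Q$ need not be sound.
\begin{lemma}\label{thread}
Let $(Q,n)$ be a minimal pair singularizing $g$, where $\cf(g)>\om$. For every large enough $\eta<g$ there are a club $C\subseteq g\setminus(\eta+1)$ and mice $Q_c$ $(c\in C)$ such that:
\begin{enumerate}
\item $(Q_c,n)$ singularizes $c$, and $Q_c|c=Q|c$.
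\item $F_c=F(Q_c,n,c,\eta)$ has range cofinal in $c$, and $F_c\subseteq F_{c'}$ for $c<c'$.
\item There is $T_c\in Q|g$ such that every transitive model of $\ZFC^-$ containing $T_c$ contains $Q_c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H=Q^n$, let $\rho$ be its height, and let $p$ be least as in (b). Take $\eta$ so large that $Y=\Hull^H(\eta,p)$ is cofinal in $g$, and contains $g$ if $g<\rho$. For $i<\rho$, let $h_i\in H$ be the part of $h_H$ whose witnesses appear by stage $i$. For $\gamma<g$ put
\[
s(i,\gamma)=\sup\bigl(g\cap h_i[Z_\gamma\times\{p\}]\bigr).
\]
By (a), $s(i,\gamma)<g$. The map $i\mapsto s(i,\eta)$ is monotone and cofinal in $g$, so $\cf(\rho)=\cf(g)>\om$. Also $Y$ is cofinal in $\rho$: otherwise, being $\Sigma_1$-elementary, it would be generated by a single $h_i$ and thus be bounded in $g$.

Hence there is a club $D$ of limit ordinals $i<\rho$ with the following properties. The restriction $H_i$ of $H$ to stage $i$ is amenable, has the same cardinals as $H$ below $i$, and is a premouse if $n=0$. Moreover $Y_i=\Hull^{H_i}(\eta,p)$ is cofinal in $i$, and contains $g$ if $g<\rho$.

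For $i\in D$, let $c_i=s(i,\eta)$ and $X_i=\Hull^{H_i}(c_i,p)$. We check that $X_i\cap g=c_i$. Suppose $\beta=h_i(z,p)<g$ with $z\in Z_{c_i}$. Choose $\gamma\in Y_i\cap g$ with $z\in Z_\gamma$, and $i'\in Y_i$ with $\beta=h_{i'}(z,p)$. Then $s(i',\gamma)\in Y_i$, so $\beta\le s(i',\gamma)<c_i$.

The $c_i$ form a club in $g$. By minimality, we can thin it to a club $C$ above $\eta$ such that for $c\in C$ and $k<n$, the set $\Hull^{Q^k}(c,p_k)$ meets $g$ in $c$, and contains $g$ if $g<\rho_k$. Given $c\in C$, take the least $i\in D$ with $c_i=c$. Let $\sigma:\bar H\to H$ invert the collapse of $X_i$, and let $\sigma(\bar p)=p$. Then $\sigma\restriction c$ is the identity and $\bar H=\Hull^{\bar H}(c,\bar p)$. By (K8), $\bar H=Q_c^n$ for a mouse $Q_c$, and $\sigma$ extends to $Q_c$. Clearly $Q_c|c=Q|c$.

To verify (a), let $k\le n$ be largest with $g<\rho_k$. By the choice of $C$ and downward induction, $Q_c^l$ has height $c$ for $k<l\le n$, while $c\in Q_c^k$ and $\sigma(c)=g$. So $c$ is regular in $Q_c^k$, and hence in $Q_c$. If there is no such $k$, the same induction shows that $Q_c$ has height $c$.

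The parameter $\bar p$ is least as in (b). Indeed, if a smaller $r$ generated $\bar H$ over $c$, then $p\in\Hull^H(c,\sigma(r))$, contrary to the choice of $p$. Therefore
\[
F_c=\{(z,\beta)\in Z_\eta\times g\mid h_i(z,p)=\beta\},
\]
which gives (1) and (2).

Finally, let $T_c\subseteq c$ code the $\Sigma_1$-theory of $H_i$ with parameters from $c\cup\{p\}$. It belongs to $H$, hence to $Q|g$. From it one recovers $\bar H$, and then $Q_c$, by finitely many transitive collapses.
\end{proof}

\section{Ultrapowers by nonregular ultrafilters}\label{ultra}
Let $\ka$ be a regular uncountable cardinal carrying a nonregular uniform ultrafilter $\calU$. We begin with a standard reduction (cf.\ \cite{Ka}, \cite{Ke}).

\begin{lemma}\label{club}
We may assume that $\calU$ contains every club, and that it either is weakly normal or has no least function.
\end{lemma}
\begin{proof}
For a club $D$, let $f_D(\alpha)=\sup(D\cap\alpha)$. Suppose every club $D$ has a subclub $D'$ with $f_{D'}<f_D$ modulo $\calU$. Then we can build a decreasing sequence of clubs $D_\xi$ ($\xi<\ka$) such that the sets $\{\alpha\mid f_{D_{\xi+1}}(\alpha)<f_{D_\xi}(\alpha)\}$ are in $\calU$. No $\alpha$ lies in infinitely many of them, so $\calU$ is regular, a contradiction.

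Thus for some $D$ we have $f_{D'}=f_D$ modulo $\calU$ for all clubs $D'\subseteq D$, and $(f_D)_*(\calU)$ contains every club. If this ultrafilter has a least function, project once more along it. The result is weakly normal, and so it also contains every club.
\end{proof}

Let $j:V\to N$ be the ultrapower by $\calU$, and let $b=[\mathrm{id}]$. The model $N$ may be ill-founded. Sets, ordinals, finiteness and countability in $N$ are always meant in the sense of $N$. By \L o\'s's theorem, Theorem \ref{K} and the lemmas of the previous section hold in $N$. Let
\[
I=\{a\mid a<j(\gamma)\text{ for some }\gamma<\ka\},\qquad N_0=\{[f]\mid|\mathrm{ran}(f)|<\ka\}.
\]
Then $N_0\prec N$, since witnesses can be chosen to depend only on the values of the parameters. Also $N_0$ includes $I$ and the range of $j$. The regularity of $\ka$ gives the following at once.
\begin{lemma}\label{small}
Suppose $x\in N_0$ has size $<j(\ka)$ in $N$. Then every element of $x$ is in $N_0$. If $x\subseteq j(\nu)$ and $\cf(\nu)\ge\ka$, then $x\subseteq j(\beta)$ for some $\beta<\nu$. In particular, for such $\nu$, each ordinal of $N_0$ below $j(\nu)$ is below some $j(\beta)$ with $\beta<\nu$.
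\end{lemma}

The next lemma says that $j(\ka^+)$ cannot be singularized by approximations from $N_0$.
\begin{lemma}\label{key}
Let $|Z|=\ka$. There is no $\subseteq$-increasing sequence $\seq{F_\nu\mid\nu<\ka^+}$ of elements of $N_0$ such that each $F_\nu$ is a partial function from $j(Z)$ to $j(\ka^+)$ taking a value $\ge j(\nu)$.
\end{lemma}
\begin{proof}
Suppose there is one. Write $Z$ as an increasing union of sets $Z^\gamma$ ($\gamma<\ka$) of size $<\ka$. By elementarity, choose $z_\nu\in N_0$ with $F_\nu(z_\nu)\ge j(\nu)$. There are $\gamma_\nu<\ka$ and $\beta_\nu<\ka^+$ with $z_\nu\in j(Z^{\gamma_\nu})$ and $F_\nu(z_\nu)<j(\beta_\nu)$. Fix $\gamma$ such that $T=\{\nu\mid\gamma_\nu=\gamma\}$ is unbounded. Take a limit point $\delta$ of $T$ that has cofinality $\ka$ and is closed under $\nu\mapsto\beta_\nu$. The set $F_\delta[j(Z^\gamma)]\cap j(\delta)$ is in $N_0$, has size $<j(\ka)$, and contains $F_\nu(z_\nu)$ for all $\nu\in T\cap\delta$. This contradicts Lemma \ref{small}.
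\end{proof}

\begin{lemma}\label{finite}
Let $\cf(\nu)=\ka$ and let $s$ be a finite set of $N$. Then there is $\beta<\nu$ such that $s\cap[j(\beta),j(\gamma))=\emptyset$ for all $\gamma<\nu$.
\end{lemma}
\begin{proof}
Let $s=[f]$ with every $f(\alpha)$ finite. If the lemma fails, there are $\ka$ disjoint intervals $J$ of $\nu$ with $\{\alpha\mid f(\alpha)\cap J\neq\emptyset\}\in\calU$. These sets witness that $\calU$ is regular.
\end{proof}

Now we introduce the collapses. Let $\Omega$ be the club of all $\nu\in(\ka,\ka^+)$ with $K|\nu\prec K|\ka^+$. For $\nu\in\Omega$ fix a bijection $e_\nu:\ka\to K|\nu$, chosen in $K$ if $(\ka^+)^K=\ka^+$. Put $X_\nu=j(e_\nu)[b]\in N$. Since $\calU$ contains every club, in $N$ we have $X_\nu\prec j(K|\nu)$ and $X_\nu\cap j(\ka)=b$. For $\nu<\nu'$ we also have $j(\nu)\in X_{\nu'}$ and $X_{\nu'}\cap j(K|\nu)=X_\nu$.

Let $\pi_\nu:P_\nu\to X_\nu$ be the inverse of the transitive collapse in $N$. For $\nu<\nu'$, $P_\nu$ is an elementary initial segment of $P_{\nu'}$ and $\pi_\nu\subseteq\pi_{\nu'}$. Let $\pi$ be the union of the $\pi_\nu$, which need not belong to $N$. For $x\in K|\ka^+$ write $\bar x=\pi^{-1}(j(x))$. Thus $\bar\ka=b$, and $P_\nu$ has height $\bar\nu$. The ordinal $\bar\nu$ is represented by the function $o_\nu$, where $o_\nu(\alpha)$ is the order type of $e_\nu[\alpha]\cap\nu$. If $\calU$ is weakly normal, then the range of $\pi$ is included in $N_0$.

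Let $G=\{a\mid a<\bar\nu\text{ for some }\nu\in\Omega\}$. For $\nu\in\Omega$ of cofinality $\ka$, say that a set $s$ is \emph{cofinal at $\nu$} if for each $\beta<\nu$ there is $\gamma<\nu$ with $s\cap[\bar\beta,\bar\gamma)\ne\emptyset$. A set cofinal in $G$ is cofinal at all $\nu$ of cofinality $\ka$ in some club. Applying $\pi_\nu$ and Lemma \ref{finite}, we see:
\begin{equation}\tag{$*$}
\text{No finite set of $N$ is cofinal at any $\nu$.}
\end{equation}

The following proof adapts Kanamori's construction of least functions \cite{Ka}.
\begin{lemma}\label{lub}
$G$ has a least upper bound $g$ in $N$, and $g$ has uncountable cofinality in $N$.
\end{lemma}
\begin{proof}
The ordinal $j(\ka)$ is an upper bound. Suppose there is no least one. For $\xi<\ka$ we choose $\nu_\xi\in\Omega$, $A_\xi\in\calU$, and a function $g_\xi$ representing an upper bound of $G$, so that whenever $\eta<\xi$ and $\alpha\in A_\eta\cap A_\xi$,
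\[
g_\eta(\alpha)>o_{\nu_\xi}(\alpha)\ \Longrightarrow\ g_\xi(\alpha)<g_\eta(\alpha).
\]
Suppose these are chosen below $\xi\le\ka$, and take $\nu\in\Omega$ above all the $\nu_\eta$. There is a club $D$ such that $o_\nu(\alpha)>o_{\nu_\eta}(\alpha)$ for $\alpha\in D$ and $\eta<\min(\xi,\alpha)$. For $\alpha\in D$ let
\[
t(\alpha)=\{\eta<\min(\xi,\alpha)\mid\alpha\in A_\eta,\ g_\eta(\alpha)>o_\nu(\alpha)\}.
\]
The ordinals $g_\eta(\alpha)$ decrease strictly along $t(\alpha)$, so $t(\alpha)$ is finite. Each $\eta<\xi$ belongs to $t(\alpha)$ for $\calU$-almost all $\alpha$. So at stage $\xi=\ka$ we find that $\calU$ is regular, a contradiction.

It remains to carry out a stage $\xi<\ka$. Let $s(\alpha)=\{g_\eta(\alpha)\mid\eta\in t(\alpha)\}\cup\{\ka\}$. By $(*)$ there is $\nu_\xi>\nu$ in $\Omega$ with $[s]\cap G\subseteq\bar\nu_\xi$. Let $m(\alpha)$ be the least element of $s(\alpha)$ above $o_{\nu_\xi}(\alpha)$. Then $[m]$ is an upper bound of $G$, and we let $[g_\xi]$ be a smaller one. The set
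\[
A_\xi=\{\alpha\in D\setminus\xi\mid o_\nu(\alpha)<o_{\nu_\xi}(\alpha),\ g_\xi(\alpha)<m(\alpha)\}
\]
is as required.

So $g$ exists. If $N$ had an increasing $\om$-sequence cofinal in $g$, one of its finite initial segments would be cofinal at some $\nu$, contrary to $(*)$.
\end{proof}

The last lemma of this section is our substitute for a least function.
\begin{lemma}\label{closure}
Let $\nu\in\Omega$ have cofinality $\ka$, and let $\varphi\in N$ be a nondecreasing ordinal-valued function on $\bar\nu$. Suppose that for each $\beta<\nu$ there is $\gamma<\nu$ with $\varphi(\bar\beta)<\bar\gamma$. Then for each $\beta<\nu$ there is a limit ordinal $c\in(\bar\beta,\bar\nu]$ that is closed under $\varphi$ and satisfies $\pi(c)\in N_0$. More precisely:
\begin{enumerate}
\item If $\calU$ is weakly normal, we can take $c=\bar\nu$.
\item If $\calU$ has no least function, we can arrange that $\pi(c)$ has cofinality $\om$ in $N$.
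\end{enumerate}
\end{lemma}
\begin{proof}
(1). If $a<\bar\nu$, then $\pi(a)\in N_0$. So $a<\bar\gamma$ for some $\gamma<\nu$ by Lemma \ref{small}, and $\varphi(a)<\bar\nu$.

(2). Let $d:\ka\to\nu\setminus(\beta+1)$ be increasing, continuous and cofinal. For club many $\alpha$, $d[\alpha]$ is a cofinal subset of $e_\nu[\alpha]\cap\nu$. Hence $d^*(\xi)=\pi_\nu^{-1}(j(d)(\xi))$ defines in $N$ an increasing continuous function on $b$. In $N$, let $\xi_0=0$, and let $\xi_{k+1}$ be the least $\xi\in(\xi_k,b)$ with $d^*(\xi)>\varphi(d^*(\xi_k))$, as long as there is one. If $\xi_k\in I$, then $\xi_{k+1}$ exists and lies in $I$.

Suppose some $\xi_k$ is not in $I$. For any nonzero $\gamma<\ka$, the last term below $j(\gamma)$ is followed by a term in $I\setminus j(\gamma)$. So the finite set $\{\xi_0,\dots,\xi_k\}$ contradicts Lemma \ref{finite}. Thus $\xi_k$ is defined and lies in $I$ for every $k<j(\om)$.

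Let $\xi_\om$ be the supremum of this sequence in $N$. If $\xi_\om\notin I$, then it is the least ordinal of $N$ above $I$, and so it is represented by a least function. Hence $\xi_\om\in I$. Now $c=d^*(\xi_\om)$ is closed under $\varphi$, and $\pi(c)=j(d)(\xi_\om)$ is in $N_0$ and has cofinality $\om$.
\end{proof}
In particular, let $C\in N$ be a club in $g$, and apply the lemma to $\varphi(a)=\min(C\setminus(a+1))$ at those $\nu$ where $C$ is cofinal. We find that $\pi(c)\in N_0$ for cofinally many $c\in C$.

\section{Regularity of uniform ultrafilters}
We are ready to prove Theorem \ref{main2}.
\begin{thm}\label{regular}
If there is no inner model with a measurable cardinal, then every uniform ultrafilter over an infinite cardinal $\ka$ is regular.
\end{thm}
\begin{proof}
This is trivial for $\ka=\om$, and it is Theorem \ref{donder} for singular $\ka$. Suppose $\calU$ is a counterexample over a regular uncountable $\ka$, and use the notation of Section \ref{ultra}. We write $K^N$ for the core model of $N$.

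In $N$, each $P_\nu$ is a mouse with no total measure. Consider the $K^N$-side of its coiteration with $K^N$, and let $\mathcal I_\nu$ be the part that uses indices below $\bar\nu$. By (K6), the last model $M_\nu$ of $\mathcal I_\nu$ satisfies $M_\nu|\bar\nu=P_\nu$. For $\nu<\nu'$, $\mathcal I_\nu$ is an initial segment of $\mathcal I_{\nu'}$.

Each $\mathcal I_\nu$ has finitely many drops. So by $(*)$ the indices at which drops occur are not cofinal at any $\nu$, and hence are bounded in $G$. Fix $\nu_0\in\Omega$ such that all drops occur in $\mathcal I_{\nu_0}$.

\begin{claim}
The sequence of the $\mathcal I_\nu$ is eventually constant.
\end{claim}
\begin{proof}
Suppose not. By (K4), beyond $\mathcal I_{\nu_0}$ the iterations follow the simple iteration $\seq{R_i}$ of the mouse $M_{\nu_0}$, which is definable in $N$. The set $\Gamma\in N$ of its critical points below $g$ is a club in $g$. If $\ka_i\in\Gamma$, then $R_i$ has the same subsets of $\ka_i$ as $P_\nu$ for all large $\nu$. In particular $\ka_i$ is regular in these $P_\nu$.

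Suppose first that $\calU$ has no least function. Then $\ka\ge\om_2$ by Theorem \ref{kanamori}. By Lemma \ref{closure} there is $c\in\Gamma$ such that $\pi(c)>j(\ka)$ has cofinality $\om$. By (K1), $\pi(c)$ is singular in $K^N$, and hence in $j(K|\ka^+)$. So $c$ is singular in $P_\nu$ for large $\nu$, a contradiction.

Suppose next that $\calU$ is weakly normal. Let $S$ be the stationary set of all $\nu\in\Omega$ of cofinality $\ka$ at which $\Gamma$ is cofinal. By Lemma \ref{closure}, for $\nu\in S$ we have $\bar\nu=\ka_i$ for a limit ordinal $i$ of $N$. Take $X\in\mathcal P(\ka^+)\cap K$ and $\nu\in S$. The set $\overline{X\cap\nu}\in R_i$ is the image of an element of some $R_{i'}$ with $i'<i$. So it either includes $\Gamma\cap[\ka_{i'},\bar\nu)$ or is disjoint from it. By weak normality, $\ka_{i'}<\bar\beta$ for some $\beta<\nu$. Then $X$ includes $S\cap[\beta,\nu)$ or is disjoint from it. By Fodor's lemma, $X$ includes a tail of $S$ or is disjoint from one. Thus the tails of $S$ induce a nonprincipal countably complete ultrafilter on $\mathcal P(\ka^+)\cap K$, contrary to (K2).
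\end{proof}

Let $M$ be the eventual value of $M_\nu$. Then $M|g$ is the union of the $P_\nu$. Either $M=K^N$, or $M$ is as in (K7) for some $\eta<g$.

\begin{claim}
$M=K^N$, and $g$ is regular in $K^N$.
\end{claim}
\begin{proof}
Otherwise Lemma \ref{exist} gives in $N$ a minimal pair $(Q,n)$ singularizing $g$, with $Q|g=M|g$. By Lemma \ref{lub} we may apply Lemma \ref{thread}, with $\eta=\bar\mu$ for a large $\mu\in\Omega$. We obtain $C$, $Q_c$ and $F_c$. For each $c\in C$, both $Q_c$ and $F_c$ belong to some $P_\nu$. By (K3) and elementarity, in $N$ the pair $(\pi(Q_c),n)$ singularizes $\pi(c)$, and $\pi(Q_c)$ agrees with $K^N$ below $\pi(c)$. So $\pi(F_c)$ belongs to the set
\[
\{F(R,k,\pi(c),j(\mu))\mid(R,k)\text{ singularizes }\pi(c),\ R|\pi(c)=K^N|\pi(c)\}.
\]
This set is countable in $N$ by Lemma \ref{few}, and it is definable from $\pi(c)$ and $j(\mu)$. Hence $\pi(c)\in N_0$ implies $\pi(F_c)\in N_0$, by Lemma \ref{small}.

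By Lemma \ref{closure} we can choose an increasing sequence of points $c_\nu\in C$ ($\nu<\ka^+$) with $c_\nu>\bar\nu$ and $\pi(c_\nu)\in N_0$. The $\pi(F_{c_\nu})$ form an increasing sequence in $N_0$ of partial functions from $j(Z_\mu)$ to $j(\ka^+)$. The range of $\pi(F_{c_\nu})$ is cofinal in $\pi(c_\nu)>j(\nu)$. This contradicts Lemma \ref{key}.
\end{proof}

By acceptability, every element of $\mathcal P(b)\cap K^N$ now belongs to some $P_\nu$. Each $\pi_\nu$ has critical point $b$. Let
\[
W_\nu=\{x\in\mathcal P(b)\cap P_\nu\mid b\in\pi_\nu(x)\}\in N.
\]
We reach a contradiction in each of two cases.

\medskip
Case 1: $(\ka^+)^K<\ka^+$. Then $\mathcal P(b)\cap P_\nu$ does not depend on $\nu$. So $W=W_\nu$ is, in $N$, a nonprincipal ultrafilter on $\mathcal P(b)\cap K^N$. Work in $N$. By (K2) there is an $\om$-sequence of functions $f_k\in K^N$ from $b$ to the ordinals that is descending modulo $W$. For a large regular $\theta$, let $R$ be the collapse of the Skolem hull of $(b+1)\cup\{f_k\mid k<\om\}$ in $K^N|\theta$. Let $f'_k$ be the image of $f_k$. The $f'_k$ still descend modulo $W$, and $R\in K^N$ by (K3).

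The model $R$ is the union of the hulls of the sets $(b+1)\cup\{f'_0,\dots,f'_k\}$. Each of these hulls is in $K^N$ and has size $|b|$ there, so its intersection with $g$ is bounded in $g$. Since $g$ has uncountable cofinality, $R$ has height $<g$. Hence $R\in K^N|g$, and $R\in P_\nu$ for some $\nu$. But then the ordinals $\pi_\nu(f'_k)(b)$ form an infinite descending sequence in $N$, which is absurd.

\medskip
Case 2: $(\ka^+)^K=\ka^+$. Then $g$ is the successor of $b$ in $K^N$. By the choice of $e_\nu$ we have $W_\nu\in K^N$, so $W_\nu\in P_{\nu'}$ for some $\nu'$.

For $c\in(\ka,\ka^+)$, call $F\in K$ \emph{the measure at $c$} if $\seq{K|c,F}$ is an active premouse and $F$ is countably complete in $K$. There is at most one such $F$, by (K9) applied in $K$. The notion is definable over $K|\ka^+$.

\begin{claim}\label{measure}
Suppose $b<c\le\bar\nu$ and $P_\nu|c\prec P_\nu$. Let $F=W_\nu\cap P_\nu|c$. If $\seq{P_\nu|c,F}$ is amenable, then in $N$, $\pi(F)$ is the measure at $\pi(c)$.
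\end{claim}
\begin{proof}
$F$ is a normal measure over $P_\nu|c$. The map $[f]\mapsto\pi(f)(b)$ embeds the ultrapower of $P_\nu|c$ by $F$ elementarily into $j(K|\ka^+)$. By amenability, $c$ is the successor of $b$ in this ultrapower. So the map is the identity below $c$ and sends $c$ to $g$. Since $K^N$ has no total measure, it has no measure with index $g$. Hence the ultrapower agrees with $P_\nu$ below $c$ and has no measure with index $c$. This shows that $\seq{P_\nu|c,F}$ is a premouse.

Take $\nu'$ with $F\in P_{\nu'}$. If $\seq{x_k\mid k<\om}\in P_{\nu'}$ is a sequence from $F$, then $b\in\pi(\bigcap_kx_k)$. So $F$ is countably complete in $P_{\nu'}$. Now apply $\pi_{\nu'}$.
\end{proof}

Let $S$ be the unbounded set of limit points $\nu$ of $\Omega$ of cofinality $\ka$ such that $W_\beta\in\bigcup_{\gamma\in\Omega\cap\nu}P_\gamma$ for all $\beta\in\Omega\cap\nu$. Fix $\nu\in S$. For $a<\bar\nu$, let $\varphi(a)$ be the least limit ordinal $a'$ such that $K^N|a'$ contains $W_\nu\cap P_\nu|a$ and includes the Skolem hull of $P_\nu|a$ in $P_\nu$. Lemma \ref{closure} applies to $\varphi$. Given $\beta\in\Omega\cap\nu$, it yields $c>\bar\beta$ as in Claim \ref{measure} with $\pi(c)\in N_0$. The measure at $\pi(c)$ is definable from $\pi(c)$, and $\pi(W_\beta)$ is its restriction to $j(K|\beta)$. As $\nu$ and $\beta$ were arbitrary, $\pi(W_\beta)\in N_0$ for every $\beta\in\Omega$.

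Again let $\nu\in S$. The set of $a<j(\nu)$ with $\pi(W_\nu)\cap K^N|a\in j(K|\nu)$ is an initial segment of $j(\nu)$. It belongs to $N_0$ and contains $j(\beta)$ for all $\beta<\nu$. By Lemma \ref{small} it is all of $j(\nu)$. So $\seq{P_\nu,W_\nu}$ is amenable, and by Claim \ref{measure}, $\pi(W_\nu)$ is the measure at $j(\nu)$. By elementarity the measure $F_\nu$ at $\nu$ exists in $V$, and $j(F_\nu)=\pi(W_\nu)$. It follows that $F_\nu\subseteq F_{\nu'}$ for $\nu<\nu'$ in $S$.

The union of the $F_\nu$ is a nonprincipal normal ultrafilter on $\mathcal P(\ka)\cap K$. Any countable subfamily of it is included in one $F_\nu$, which has an enumeration of length $\ka$ in $K$. The diagonal intersection of this enumeration is in the ultrafilter, so it is unbounded in $\ka$. Since $\cf(\ka)>\om$, the subfamily has nonempty intersection. This contradicts (K2) and completes the proof.
\end{proof}

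\section{Consistency strength of small ultrafilter numbers}
Theorem \ref{regular}, Corollary \ref{maxchar} and (K1) together yield:
\begin{thm}\label{value}
If there is no inner model with a measurable cardinal, then every uniform ultrafilter over a cardinal $\ka\ge2^\om$ has character $2^\ka$.
\end{thm}
Below the continuum our argument does not determine $\fraku(\ka)$. Under the same assumption, Theorems \ref{char} and \ref{regular} give only $\cof({}^\ka\om)\le\max(\fraku(\ka),\mathfrak d)$.

\begin{cor}\label{inacc}
Each of the following implies that there is an inner model with a measurable cardinal:
\begin{enumerate}
\item $\fraku(\ka)<2^\ka$ for some strongly inaccessible $\ka$.
\item $2^\om\le\om_{\om+1}$ and $\fraku(\om_{\om+1})<2^{\om_{\om+1}}$.
\item $\cf(\fraku(\ka))\le\ka$ for some $\ka\ge2^\om$.
\end{enumerate}
\end{cor}

\begin{thm}\label{equi}
Over $\ZFC$, the following are equiconsistent:
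\begin{enumerate}
\item There is a measurable cardinal.
\item Some uniform ultrafilter over an infinite cardinal is not regular.
\item $|{}^\ka A/\calU|<|A|^\ka$ for some infinite $A$ and $\ka$ and some uniform ultrafilter $\calU$ over $\ka$.
\item $\fraku(2^\om)<2^{2^\om}$.
\item $\fraku(\ka)<2^\ka$ for some $\ka\ge2^\om$.
\end{enumerate}
\end{thm}
\begin{proof}
A normal measure witnesses (3) with $A=\om$. Next, (3) implies (2), because $|{}^\ka A/\calU|=|A|^\ka$ for regular $\calU$ (\cite[Section 4.3]{CK}). By Theorem \ref{regular}, (2) gives an inner model of (1).

By Theorem \ref{RSthm}, (4) can be forced from (1). Clearly (4) implies (5), and (5) gives an inner model of (1) by Theorem \ref{value}.
\end{proof}

We have not determined the exact strength of the first two statements in Corollary \ref{inacc}. We close with these and two related problems.
\begin{question}
\begin{enumerate}
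\item What is the exact consistency strength of $\fraku(\ka)<2^\ka$ for a strongly inaccessible $\ka$? What about $\fraku(\om_{\om+1})<2^{\om_{\om+1}}$ together with $2^\om\le\om_{\om+1}$?
\item Does $\ZFC$ prove that every regular ultrafilter over a cardinal $\ka\ge2^\om$ has character $2^\ka$?
\item Is it consistent that a nonregular uniform ultrafilter over a regular cardinal has no least function?
\end{enumerate}
\end{question}

\end{document}
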